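# Determinants of high-dimensional log-concave samples with application to Sylvester's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the determinant of a matrix whose rows are independent copies of a log-concave vector in isotropic position. No symmetry or independence of coordinates is assumed. We find the asymptotics of every nonnegative moment of the absolute determinant, and we identify its distribution up to an error that is a negative power of the dimension. Both depend on the population only through the variance of the squared radius. As an application, we solve Sylvester's problem asymptotically for all convex bodies: the expected volume of a random simplex is given, with relative error tending to zero, by an explicit function of the isotropic constant and the thin-shell variance. The log-volume obeys a universal central limit theorem.

*MSC:* Primary 60B20; secondary 52A22, 60F05.

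*Keywords:* Random determinant, log-concave distribution, random simplex, Sylvester's problem.

## 1. Introduction

Random determinants appear in multivariate analysis as generalized variances and in geometry as volumes. Let $x_1,\dots,x_n$, $n\le p$, be independent copies of a vector $x\in\mathbb R^p$ with $\mathbb E xx'=I_p$, and put
$$D_n=\det(x_i'x_j)_{i,j\le n}.$$
For $n=p$ this is the squared determinant of the matrix with rows $x_i'$.

For a normal population, $D_n$ is a product of independent chi-square variables. For independent coordinates, the asymptotic normality of $\log D_p$ goes back to Girko (1979). Nguyen and Vu (2014) proved it with the rate $(\log p)^{-1/3+o(1)}$. Bao, Pan and Zhou (2015) and Liu et al. (2026) treated heavier tails. The fourth and sixth moments of the determinant were computed by Nyquist, Rice and Riordan (1954) and Beck, Lv and Potechin (2023), by expansions that apply to even powers only.

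The geometric side is older. Sylvester's problem asks for the expected volume of the simplex spanned by $d+1$ uniform points in a convex body $K\subset\mathbb R^d$. Kingman (1969) solved it for balls in all dimensions. For the simplex, a case raised by Klee (1969), and for the cube, already $d=3$ is difficult (Buchta and Reitzner, 2001; Zinani, 2003). For general bodies, the answer has been related to the isotropic constant up to factors exponential in $d$; see Meckes (2005) and Pivovarov (2010). Limit theorems for the log-volume are known for spherical and elliptical populations (Grote, Kabluchko and Thäle, 2019; Heiny, Johnston and Prochno, 2022; Gusakova, Heiny and Thäle, 2023), and for independent coordinates and $\ell_q$-balls (Alonso-Gutiérrez et al., 2021). To our knowledge, neither the asymptotic expected volume nor the limit law has been found for a general convex body. Recent work on dependent samples gives local spectral laws and edge universality (Bao and Xu, 2022; Fan et al., 2026; Ma and Misiakiewicz, 2026; Chen and Lyu, 2026), but these results do not determine a determinant within a constant factor.

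Our starting point is an idea of Hu, Li, Liu and Zhou (2019). They insert the exact covariance of quadratic forms in a spherical vector into a martingale decomposition, and find that the dependence among coordinates enters through the single number $\tau-2$, where
$$\tau=p^{-1}\operatorname{Var}|x|^2 .$$
For a $k$-dimensional subspace $H$ with orthogonal projection $P_H$, their identity gives
$$\nu(H):=\operatorname{Var}|P_Hx|^2-2k=(\tau-2)\frac{k(k+2)}{p+2}.\tag{1.1}$$
The relevance to $D_n$ comes from writing it as a product of squared heights $|P_Hx|^2$. The height in dimension $k$ changes a moment of $D_n$, relative to the normal case, by a factor $1+O(\nu(H)/k^2)$. Under (1.1) these corrections have a bounded sum.

Three difficulties arise outside the spherical class. First, the equality in (1.1) fails: for the cube and a coordinate subspace, $\nu(H)=-6k/5$. The optimal general bound $|\nu(H)|\le Ck$ leaves an error of order $\log p$ in $\log D_p$, whose fluctuations are only of order $\sqrt{\log p}$. We show instead that $\nu(H)/k^2$ is nearly conserved along the random subspaces generated by the sample. Second, moments of $D_p$ are carried by rare events, so the one-step estimates must hold for every subspace. Third, the last heights have fluctuations of order one, and their whole distribution must be identified.

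Section 2 states the results on determinants, and Section 3 applies them to random simplices. The proofs are in Section 4. The Appendix states the cited results and proves a supporting lemma.

## 2. High-dimensional theory for $D_n$

We assume throughout that $\mathbb E xx'=I_p$ and that one of the following holds.

*Assumption (a).* The vector $x$ has a log-concave density on an affine subspace of $\mathbb R^p$. Its mean need not be zero.

*Assumption (b).* The coordinates of $x$ are independent and centered. For each $q$, their $q$th absolute moments are bounded by a constant not depending on $p$.

In both cases $\tau$ is bounded, by Lemma A.1. We use the convention $0^s=0$ for $\Re s\ge0$. For a normal population, $\mathbb E D_n^s$ equals
$$\mathfrak g(s)=\prod_{k=p-n+1}^p\frac{2^s\,\Gamma(k/2+s)}{\Gamma(k/2)} .$$

**Theorem 2.1.** *Suppose that Assumption (a) or (b) holds. For every $S>0$ there are $C,c>0$ such that, for all $1\le n\le p$ and all complex $s$ with $|s|\le S$ and $\Re s\ge0$,*
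$$\Big|\mathbb E D_n^s-\mathfrak g(s)\exp\Big\{\frac np\,(\tau-2)\,\frac{s(s-1)}2\Big\}\Big|\le Cp^{-c}\,\mathfrak g(\Re s).$$
*The constants depend only on $S$ and, under (b), on the moment bounds.*

For real $s$ the error is a relative one.

**Example 2.1.** Take $n=p$ and i.i.d. coordinates with fourth moment $m_4$, so that $\tau-2=m_4-3$. For $s=2,3$ the correction factors are $e^{m_4-3}$ and $e^{3(m_4-3)}$, in agreement with the known formulas.

**Example 2.2.** For a $p\times p$ matrix of independent random signs, $\tau=0$. Taking $s=1/2$ gives
$$\mathbb E|\det|=e^{1/4}\pi^{-1/2}\,2^{p/2}\,\Gamma\Big(\frac{p+1}2\Big)\big(1+O(p^{-c})\big).$$

We next describe the distribution of $\Lambda=\log D_p$, with $\log0=-\infty$. Let $b_k\sim\mathrm{Beta}(k/2,(p-k)/2)$, $1\le k<p$, and $\xi\sim N(-\tau/2,\tau)$ be independent. Put
$$\Lambda^\circ=p\log p+\sum_{k=1}^{p-1}\log b_k+\xi .$$

**Theorem 2.2.** *Suppose that Assumption (a) or (b) holds. Then, for $p\ge2$,*
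$$\sup_v|\mathbb P(\Lambda\le v)-\mathbb P(\Lambda^\circ\le v)|\le Cp^{-c}.\tag{2.1}$$
*Consequently, with $\Phi$ the standard normal distribution function,*
$$\sup_v\Big|\mathbb P\Big(\frac{\Lambda-\log(p-1)!}{\sqrt{2\log p}}\le v\Big)-\Phi(v)\Big|\le\frac C{\sqrt{\log p}}.\tag{2.2}$$

**Remark 2.1.** The variable $\Lambda^\circ-\xi$ is the log squared determinant of $p$ vectors uniform on the sphere of radius $\sqrt p$, and $\xi$ accounts for the radii. Thus the separation of radius and direction found by Hu et al. (2019) persists without any symmetry. Since $\mathbb E\Lambda^\circ$ contains the term $-\tau/2$, the rate in (2.2) cannot be improved by any centering that ignores the population.

## 3. Random simplices in high-dimensional convex bodies

### 3.1. Sylvester's problem

Let $K\subset\mathbb R^d$ be a convex body. Let $\Delta_K$ be the convex hull of $d+1$ independent uniform points in $K$, and put
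$$\mathcal S(K)=\mathbb E\operatorname{vol}(\Delta_K)/\operatorname{vol}(K).$$
The probability that $d+2$ uniform points are not in convex position is $(d+2)\mathcal S(K)$.

Since $\mathcal S$ is affine invariant, we may assume that a uniform point $w$ of $K$ has mean zero and identity covariance. The isotropic constant and the thin-shell variance of $K$ are then
$$L_K=\operatorname{vol}(K)^{-1/d},\qquad \tau_K=d^{-1}\operatorname{Var}|w|^2 .$$

**Theorem 3.1.** *There is a universal $c>0$ such that, uniformly over all convex bodies $K\subset\mathbb R^d$,*
$$\mathcal S(K)=\frac{2^{(1-d)/2}}{\Gamma\big(\frac{d+1}2\big)}\;L_K^d\;e^{(2-\tau_K)/8}\,\big(1+O(d^{-c})\big).\tag{3.1}$$

*Proof.* The vector $x=(w',1)'$ satisfies Assumption (a) with $p=d+1$ and $\tau=\tau_K+O(1/d)$. Moreover,
$$\operatorname{vol}(\Delta_K)/\operatorname{vol}(K)=L_K^d\,D_p^{1/2}/d!\,.\tag{3.2}$$
Apply Theorem 2.1 with $n=p$ and $s=1/2$. Here $\mathfrak g(1/2)=2^{(d+1)/2}\Gamma(d/2+1)/\sqrt\pi$, and $d!=2^d\,\Gamma(\frac{d+1}2)\Gamma(\frac d2+1)/\sqrt\pi$ by the duplication formula. ∎

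Table 1 lists the parameters of three classical bodies. Its last row answers Klee's question asymptotically. The leading term of (3.1) is already within 3% of the exact values at $d=3$.

*Table 1. Parameters in (3.1) and a comparison at $d=3$.*

| $K$ | $L_K^d$ | $\tau_K$ | (3.1), $d=3$ | Exact, $d=3$ |
|---|---|---|---|---|
| Ball | $\dfrac{\Gamma(d/2+1)}{(\pi(d+2))^{d/2}}$ | $\dfrac4{d+4}$ | 0.01276 | 0.01259 |
| Cube | $12^{-d/2}$ | $\dfrac45$ | 0.01397 | 0.01384 |
| Simplex | $\dfrac{d!}{(d+1)^{(d+1)/2}(d+2)^{d/2}}$ | $\dfrac{4(d+1)^2}{(d+3)(d+4)}$ | 0.01780 | 0.01740 |

**Remark 3.1.** The simplex $\Sigma$ is conjectured to maximize both $\mathcal S(K)$ and $L_K$. We prove neither conjecture, but (3.1) shows that they are nearly equivalent. The first implies $L_K\le(1+C/d)L_\Sigma$. The second implies $\mathcal S(K)\le(e^{1/2}+o(1))\mathcal S(\Sigma)$.

### 3.2. Fluctuations of the volume

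Combining (3.2) with (2.2) gives the following.

**Theorem 3.2.** *There is a universal $C$ such that, for every convex body $K\subset\mathbb R^d$, $d\ge2$,*
$$\sup_v\bigg|\mathbb P\bigg(\frac{\log\frac{\operatorname{vol}(\Delta_K)}{\operatorname{vol}(K)}-d\log L_K+\frac12\log d!}{\sqrt{\frac12\log d}}\le v\bigg)-\Phi(v)\bigg|\le\frac C{\sqrt{\log d}} .$$

## 4. Proofs of Theorems 2.1 and 2.2

### 4.1. Sketch of the proof of Theorem 2.1

We may assume $S\ge2$. Write $\sigma=\Re s$, $\beta=s(s-1)/2$ and $k_*=p-n$. We denote the $L^q$ norm by $\|\cdot\|_q$ and the Hilbert–Schmidt norm by $\|\cdot\|_{HS}$. In dimension $k$, the letter $\lambda$ stands for a positive quantity bounded by $C(\log(k+2))^C$. It may depend on $q$ and change from line to line.

We use Girko's method of perpendiculars. Relabel the sample as $x_p,x_{p-1},\dots,x_{k_*+1}$. Starting from $H_p=\mathbb R^p$, put
$$y_k=P_{H_k}x_k,\qquad R_k=|y_k|^2,\qquad u_k=y_k/|y_k|,\qquad H_{k-1}=H_k\cap u_k^\perp .$$
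If $y_k=0$, choose the unit vector $u_k\in H_k$ by a fixed measurable rule. Then $\dim H_k=k$ and $D_n=\prod_{k>k_*}R_k$. Let $\mathcal F_k$ be generated by $\{x_j:j>k\}$. The space $H_k$ is $\mathcal F_k$-measurable, and $x_k$ is independent of $\mathcal F_k$.

Define
$$g_k(s)=\mathbb E(\chi_k^2/k)^s,\qquad G_k(s)=\prod_{k_*<j\le k}g_j(s),\qquad M_k(s)=G_k(s)\prod_{k<j\le p}(R_j/j)^s .$$
Then $|M_k(s)|\le M_k(\sigma)$, and $g_k(\sigma)$ is bounded below uniformly in $k\ge1$ and $\sigma\in[0,S]$. Dividing by $\prod_{k>k_*}k^s$, we see that Theorem 2.1 is equivalent to
$$\mathbb EM_{k_*}(s)=G_p(s)\,e^{\beta(\tau-2)n/p}+O(p^{-c})\,G_p(\sigma).\tag{4.1}$$

The main device is the corrector
$$V(H)=\theta_k\,\nu(H),\qquad \theta_k=(k-k_*)/k^2,\qquad k=\dim H\ge k_*,$$
with $\theta_0=0$. Put $V_k=V(H_k)$. Lemma A.1(ii) and the definition give
$$|V(H)|\le C,\qquad V_p=(\tau-2)n/p,\qquad V_{k_*}=0 .$$

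The proof has four steps.

- **Step 1.** We show that $M_k(s)e^{\beta V_k}$ is a martingale up to summable errors, and that each step contracts traceless matrices.
- **Step 2.** We iterate these estimates.
- **Step 3.** We apply the contraction to a Stein kernel, and deduce that the last heights are nearly chi-square.
- **Step 4.** We telescope to obtain (4.1).

### 4.2. One step of the recursion

Let $\kappa$ be the symmetric tensor
$$\kappa_{abcd}=\mathbb E\,x^ax^bx^cx^d-\delta_{ab}\delta_{cd}-\delta_{ac}\delta_{bd}-\delta_{ad}\delta_{bc},$$
where $x^a$ are the coordinates of $x$. Let $\kappa_H$ be its restriction to $H$. For symmetric matrices $A,B$,
$$\kappa(A,B):=\sum\kappa_{abcd}A_{ab}B_{cd}=\operatorname{Cov}(x'Ax,x'Bx)-2\operatorname{tr}AB .$$
Thus $\nu(H)=\kappa(P_H,P_H)$. By Lemma A.1(i), if $A$ and $B$ are supported on $H$, then
$$|\kappa(A,B)|\le\lambda\|A\|_{HS}\|B\|_{HS}.\tag{4.2}$$
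For any $p\times p$ matrix $A$, write
$$A_H^\circ=P_HAP_H-k^{-1}\operatorname{tr}(P_HA)P_H$$
for the traceless part of its compression to $H$.

**Lemma 4.1.** *Let $H$ be any nonrandom subspace of dimension $k>k_*$. Put $y=P_Hx$, $R=|y|^2$, $u=y/|y|$, $\tilde H=H\cap u^\perp$ and*
$$\zeta=(R/k)^s\,e^{\beta(V(\tilde H)-V(H))}.$$
*For $|s|\le S$ and $\sigma\ge0$,*
$$\mathbb E\zeta=g_k(s)+O(k^{-4/3}).\tag{4.3}$$
*If $s=\sigma$ is real, then for every nonrandom matrix $A$,*
$$\mathbb E\,\zeta\|A^\circ_{\tilde H}\|_{HS}^2\le g_k(\sigma)\big(1-2/k+Ck^{-4/3}\big)\|A^\circ_H\|_{HS}^2 .\tag{4.4}$$

*Proof.* Put $\rho=R/k-1$ and $\nu=\nu(H)$. By Lemma A.1(i), $\|\rho\|_q\le\lambda k^{-1/2}$ for every $q$. Hence $(R/k)^s$ has bounded moments of all orders, and the event $\{|\rho|>1/2\}$ has probability $O(k^{-m})$ for every fixed $m$. We also have $\|A^\circ_{\tilde H}\|_{HS}\le\|A^\circ_H\|_{HS}$. Both claims are therefore trivial for bounded $k$, and we assume that $k$ is large.

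Since $\mathbb E\rho=0$ and $\mathbb E\rho^2=(2k+\nu)/k^2$, Taylor's formula on $\{|\rho|\le1/2\}$ gives
$$\mathbb E(R/k)^s=1+\beta\,\frac{2k+\nu}{k^2}+O(\lambda k^{-3/2}),\qquad\|(R/k)^s-1\|_q\le\lambda k^{-1/2}.\tag{4.5}$$
For a normal vector $\nu=0$, so
$$g_k(s)=1+2\beta/k+O(k^{-4/3}).\tag{4.6}$$

Let $A$ be traceless and supported on $H$. Then $|u'Au|\le2|y'Ay|/k$ on $\{|\rho|\le1/2\}$, and $|u'Au|\le\|A\|_{HS}$ always. Hence
$$\|u'Au\|_q\le\lambda k^{-1}\|A\|_{HS}.\tag{4.7}$$

Let $B$ be the symmetric matrix on $H$ defined by $\operatorname{tr}BA=\kappa(P_H,A)$ for all symmetric $A$ on $H$. Then $\operatorname{tr}B=\nu$, and $\|B\|_{HS}\le\lambda\sqrt k$ by (4.2). Since $P_{\tilde H}=P_H-uu'$,
$$\nu(\tilde H)=(1-2/k)\,\nu-2u'B_H^\circ u+\kappa(uu',uu').\tag{4.8}$$
By (4.7), the middle term is at most $\lambda k^{-1/2}$ in $L^q$. By (4.2), the last term is at most $\lambda$ in absolute value.

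The mean of the last term is smaller. Lemma A.1(ii) and (iii) give
$$\mathbb E\kappa(yy',yy')=\|\kappa_H\|_{HS}^2+3\nu=O(\lambda k).$$
Since $\kappa(yy',yy')=k^2(1+\rho)^2\kappa(uu',uu')$, it follows that $\mathbb E\kappa(uu',uu')=O(\lambda k^{-1/2})$.

Now $0\le\theta_{k-1}\le2/k$ and $\theta_{k-1}(1-2/k)-\theta_k=-k^{-2}+O(k^{-3})$. By (4.8), the difference $\delta=V(\tilde H)-V(H)$ therefore satisfies
$$|\delta|\le C,\qquad\|\delta\|_q\le\lambda/k,\qquad\mathbb E\delta=-\nu/k^2+O(\lambda k^{-3/2}).$$
Expanding $e^{\beta\delta}$ and using (4.5), we obtain
$$\mathbb E\zeta=\mathbb E(R/k)^s+\beta\,\mathbb E\delta+O(\lambda k^{-3/2})=1+2\beta/k+O(\lambda k^{-3/2}).$$
The terms in $\nu$ have cancelled, and (4.3) follows from (4.6). We also get $\|\zeta-1\|_q\le\lambda k^{-1/2}$.

For (4.4), we may assume that $A=A_H^\circ$ and $\|A\|_{HS}=1$. Removing the trace decreases the norm, so
$$\|A_{\tilde H}^\circ\|_{HS}^2\le\|P_{\tilde H}AP_{\tilde H}\|_{HS}^2=1-|Au|^2-|A'u|^2+(u'Au)^2 .$$
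By (4.7), $\mathbb E\zeta(u'Au)^2\le\lambda k^{-2}$. Next, $\mathbb E|Ay|^2=1$, and $|Ay|^2$ has $L^2$ norm at most $\lambda$ by Lemma A.1(i). As $\zeta\ge0$, the Cauchy–Schwarz inequality gives
$$\mathbb E\zeta|Au|^2\ge\frac1k\,\mathbb E\Big[\frac{\zeta\,1_{\{|\rho|\le1/2\}}}{1+\rho}\,|Ay|^2\Big]\ge\frac1k-\lambda k^{-3/2}.$$
The same bound holds for $A'$. Together with (4.3) and (4.6), this proves (4.4). ∎

### 4.3. Iteration

**Lemma 4.2.** *For $\sigma\in[0,S]$, $k_*\le k\le j\le p$ and every nonrandom matrix $A$,*
$$\mathbb E[M_k(\sigma)\mid\mathcal F_j]\le CM_j(\sigma),\tag{4.9}$$
$$\mathbb E\,M_k(\sigma)\|A^\circ_{H_k}\|_{HS}^2\le C(k/p)^2\|A\|_{HS}^2\,G_p(\sigma).\tag{4.10}$$

*Proof.* Take $s=\sigma$, and apply Lemma 4.1 conditionally on $\mathcal F_i$ with $H=H_i$. By (4.3),
$$\mathbb E\big[M_{i-1}(\sigma)e^{\beta V_{i-1}}\mid\mathcal F_i\big]\le(1+Ci^{-4/3})\,M_i(\sigma)e^{\beta V_i}.$$
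The product of these factors is bounded and $|V_i|\le C$, which gives (4.9). The same argument with (4.4) gives (4.10), because
$$\prod_{k<i\le p}(1-2/i+Ci^{-4/3})\le C(k/p)^2\qquad(k\ge1).$$
For $k=0$ the left side of (4.10) is zero. ∎

### 4.4. Normal approximation of the last heights

Put $l=\lceil p^{1/3}\rceil$ and $\gamma=1/(2S+4)$.

**Lemma 4.3.** *Suppose $k_*<l$. There is a nonnegative function $\eta$ on $l$-dimensional subspaces such that, for $\sigma\in[0,S]$,*
$$\mathbb E\,M_l(\sigma)\,\eta(H_l)\le Cp^{-\gamma/7}G_p(\sigma).\tag{4.11}$$
*Moreover, whenever $H\subset F$, $\dim F=l$, $1\le k=\dim H\le l/2$ and $0\le\Re s\le S$,*
$$\big|\mathbb E(|P_Hx|^2/k)^s-g_k(s)\big|\le C(1+|s|)^3\,k\,\eta(F).\tag{4.12}$$

*Proof. Definition of $\eta$.* Under (a), let $\mu=\mathbb Ex$, so that $|\mu|\le1$. We construct a Stein kernel as in Courtade, Fathi and Pananjady (2019). Let $\psi$ be a smooth vector field which, together with its Jacobian $\nabla\psi$, grows at most polynomially. The Poincaré inequality (A.1) gives
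$$|\mathbb E(x-\mu)'\psi(x)|^2\le Cp\log(p+2)\,\mathbb E\|\nabla\psi(x)\|_{HS}^2 .$$
By the Riesz representation theorem, there is a matrix-valued function $T$ with
$$\mathbb E(x-\mu)'\psi(x)=\mathbb E\langle T(x),\nabla\psi(x)\rangle,\qquad\mathbb E\|T(x)\|_{HS}^2\le Cp\log(p+2).\tag{4.13}$$

Let $e_i$ be the standard basis vectors, and define $\omega(F)\ge0$ by
$$\omega(F)^2=\begin{cases}\mathbb E\|T(x)^\circ_F\|_{HS}^2+|P_F\mu|^2&\text{under (a)},\\[2pt] \sum_i|P_Fe_i|^4&\text{under (b)}.\end{cases}$$
Put $\eta=(l^{-1/2}+\omega)^\gamma$.

For any vector $v$ we have $\|(vv')_F^\circ\|_{HS}^2=(1-1/l)|P_Fv|^4$. Under (a), apply (4.10) to each value of $T$ and integrate over the law of $x$. Apply it also to $\mu\mu'$, followed by the Cauchy–Schwarz inequality and (4.9). Under (b), apply it to each $e_ie_i'$. In both cases,
$$\mathbb E\,M_l(\sigma)\big(l^{-1/2}+\omega(H_l)\big)^2\le Cp^{-1/3}\log(p+2)\,G_p(\sigma).$$
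Hölder's inequality and (4.9) now give (4.11).

*Smooth test functions.* Let $y=P_Hx$, and let $z$ be standard normal on $H$. Let $h$ be smooth and compactly supported on $H$, with derivatives of orders $1,2,3$ bounded by one in operator norm. We claim that
$$|\mathbb Eh(y)-\mathbb Eh(z)|\le d_0:=Ck\big(l^{-1/2}+\omega(F)\big).\tag{4.14}$$
By Mehler's formula, Stein's equation $\Delta f(v)-v'\nabla f(v)=h(v)-\mathbb Eh(z)$ has a smooth solution obeying the same derivative bounds. It suffices to bound $\mathbb E[\Delta f(y)-y'\nabla f(y)]$.

Under (b), the third derivative of $f(P_Hx)$ in the $i$th coordinate is at most $|P_He_i|^3$. A Taylor expansion in each coordinate gives the bound $C\sum_i|P_He_i|^3\le C\sqrt k\,\omega(F)$, as required.

Under (a), write $P_FTP_F=\vartheta P_F+T_F^\circ$, where $\vartheta=\vartheta(x)$ is a scalar. Taking $\psi(x)=\nabla f(P_Hx)$ in (4.13) gives
$$|\mathbb E\,y'\nabla f(y)-\mathbb E\,\vartheta\,\Delta f(y)|\le C\sqrt k\,\omega(F).$$

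To replace $\vartheta$ by one, let $Q=P_F-P_H$ and $a=\Delta f$, so that $|a|\le k$ and $|\nabla a|\le k$. Take $\psi(x)=a(P_Hx)\,Qx$. Its Jacobian is $aQ+Qx(\nabla a)'$. This matrix is supported on $F$, has trace $(l-k)a$, and satisfies $\mathbb E\|\nabla\psi\|_{HS}^2\le4k^2l$. Hence (4.13) gives
$$(l-k)\,\mathbb E(\vartheta-1)a=\mathbb E\big[(|Qx|^2-(l-k)-\mu'Qx)\,a\big]-\mathbb E\langle T_F^\circ,\nabla\psi\rangle .$$
By Lemma A.1(ii), the right side is at most $Ck\sqrt l\,(1+\omega(F))$ in absolute value. Since $l-k\ge l/2$, this proves (4.14).

*Powers.* The left side of (4.12) is bounded, so we may assume that $\varepsilon=d_0^\gamma<1/2$. Multiply $(|v|^2/k)^s$ by a smooth radial cutoff that equals one on $\varepsilon\le|v|\le1/\varepsilon$ and vanishes outside $\varepsilon/2\le|v|\le2/\varepsilon$. The product has its first three derivatives bounded by $C(1+|s|)^3\varepsilon^{-2S-3}$. By (4.14), its expectations at $y$ and $z$ differ by at most $C(1+|s|)^3\varepsilon$.

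It remains to bound the discarded parts. On $\{|v|\le\varepsilon\}$ the power has modulus at most one. Applying (4.14) to a bump function gives
$$\mathbb P(|y|\le\varepsilon)\le\mathbb P(|z|\le2\varepsilon)+C\varepsilon^{-3}d_0\le C\varepsilon .$$
The part $\{|y|>1/\varepsilon\}$ contributes at most $C\sqrt k\,\varepsilon$, by the Cauchy–Schwarz and Markov inequalities. The same bounds hold for $z$. Since $\sqrt k\,\varepsilon\le Ck\,\eta(F)$, we obtain (4.12). ∎

### 4.5. Completion of the proof of Theorem 2.1

For bounded $p$, (4.1) follows from (4.9). Let $p$ be large, and put $k_0=\lceil p^{\gamma/21}\rceil$, so that $k_0\le l/2$. By (4.3) and (4.9),
$$\big|\mathbb EM_{k-1}(s)e^{\beta V_{k-1}}-\mathbb EM_k(s)e^{\beta V_k}\big|\le Ck^{-4/3}\,\mathbb EM_k(\sigma)\le Ck^{-4/3}G_p(\sigma).$$
Summing over $k>k_1:=\max(k_*,k_0)$ gives
$$\mathbb EM_{k_1}(s)e^{\beta V_{k_1}}=G_p(s)e^{\beta V_p}+O(k_0^{-1/3})\,G_p(\sigma).\tag{4.15}$$
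If $k_*\ge k_0$, then $V_{k_1}=0$ and this is (4.1).

Suppose now that $k_*<k_0$. For $k_*\le k\le k_0$ we have $H_k\subset H_l$. Since $\eta(H_l)$ is $\mathcal F_l$-measurable, (4.9) and (4.11) give
$$\mathbb EM_k(\sigma)\eta(H_l)\le Cp^{-\gamma/7}G_p(\sigma).\tag{4.16}$$
Note that $\nu(H)/k^2=\mathbb E(|P_Hx|^2/k)^2-g_k(2)$. Hence (4.12) with $s=2$ shows that $|V_{k_0}|\le Ck_0^2\,\eta(H_l)$. By (4.16), removing the factor $e^{\beta V_{k_0}}$ from (4.15) costs at most $Ck_0^2p^{-\gamma/7}G_p(\sigma)$.

Finally, apply (4.12) conditionally on $\mathcal F_k$ for each $k_*<k\le k_0$, and use (4.16). We obtain
$$|\mathbb EM_{k_*}(s)-\mathbb EM_{k_0}(s)|\le C(1+|s|)^3k_0^2\,p^{-\gamma/7}G_p(\sigma).\tag{4.17}$$
This holds for $0\le\sigma\le S$ and any imaginary part of $s$. Since $k_0^2p^{-\gamma/7}\le4p^{-\gamma/21}$, (4.1) follows with $c=\gamma/63$. ∎

### 4.6. Proof of Theorem 2.2

Take $n=p$ and $S=2$, and assume that $p$ is large. Let
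$$\varphi(t)=\mathbb E[e^{it\Lambda};D_p>0],\qquad\varphi^\circ(t)=\mathbb Ee^{it\Lambda^\circ}.$$
Since $\mathbb Eb_k^s=(k/p)^sg_k(s)/g_p(s)$, with $s=it$ we have
$$\varphi^\circ(t)=(p!)^{s}\,G_p(s)\,g_p(s)^{-p}\,e^{\beta\tau}.$$
For $|t|\le1$, (4.6) gives $g_p(s)^{-p}=e^{-2\beta}(1+O(p^{-1/3}))$. Theorem 2.1 then shows that $|\varphi(t)-\varphi^\circ(t)|\le Cp^{-c}$.

For $|t|\ge1$ we show that both functions are small. The product formula
$$|g_k(it)|^2=\prod_{j\ge0}\Big(1+\frac{t^2}{(k/2+j)^2}\Big)^{-1}$$
shows that $|g_k(it)|$ decreases in $|t|$ and that $|g_p(it)|\ge e^{-Ct^2/p}$. By (4.6), $|g_k(i)|=1-1/k+O(k^{-4/3})$. Hence $|G_{k_0}(it)|\le C/k_0$.

Now (4.17) gives $|\varphi(t)|\le C/k_0+C|t|^3p^{-\gamma/21}$. Keeping only the factors $b_1,\dots,b_{k_0}$ gives $|\varphi^\circ(t)|\le Ck_0^{-1}e^{Ck_0t^2/p}$. Thus, for a small $c_1>0$ and $r=p^{c_1/6}$,
$$\sup_{|t|\le r}|\varphi(t)-\varphi^\circ(t)|\le Cr^3p^{-c_1}=Cr^{-3}.$$

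Let $I$ be a subinterval of $J=[\mathbb E\Lambda^\circ-r,\mathbb E\Lambda^\circ+r]$. Approximate $1_I$ from above and below by smooth functions $f$ with transition width $r^{-1/2}$. They can be chosen so that $|\hat f(t)|\le C\min(r,r^{1/2}t^{-2})$. Fourier inversion gives
$$|\mathbb Ef(\Lambda)-\mathbb Ef(\Lambda^\circ)|\le Cr^{-1/2}.$$
The density of $\log b_1$ is bounded uniformly in $p$, and so is that of $\Lambda^\circ$. Therefore
$$|\mathbb P(\Lambda\in I)-\mathbb P(\Lambda^\circ\in I)|\le Cr^{-1/2}.$$

The digamma and trigamma expansions give
$$\mathbb E\Lambda^\circ=\log(p-1)!+O(1),\qquad\operatorname{Var}\Lambda^\circ=2\log p+O(1).\tag{4.18}$$
By Chebyshev's inequality, $\mathbb P(\Lambda^\circ\notin J)\le Cr^{-1/2}$. Taking $I=J$, we get the same bound for $\Lambda$. This proves (2.1).

The product of $b_k$ with an independent $\chi_p^2$ variable has the law $\chi_k^2$. By Jensen's inequality, the third absolute central moment of $\log b_k$ is at most that of $\log\chi_k^2$, which is $O(k^{-3/2})$. The Berry–Esseen theorem for independent summands, together with (4.18) and (2.1), gives (2.2). ∎

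## Appendix

We use three results on a log-concave vector $y\in\mathbb R^k$. All constants in them are independent of $k$ and of the law of $y$.

1. (Klartag, 2023.) If $\operatorname{Cov}(y)\le I$, then for every locally Lipschitz $f$,
$$\operatorname{Var}f(y)\le C\log(k+2)\,\mathbb E|\nabla f(y)|^2.\tag{A.1}$$
2. (Klartag and Lehec, 2025.) If $\mathbb Ey=0$ and $\operatorname{Cov}(y)=I$, then $\operatorname{Var}|y|^2\le Ck$.
3. (Bourgain, 1991; Carbery and Wright, 2001.) If $f$ is a polynomial of degree at most two, then $\|f(y)\|_q\le C_q\|f(y)\|_2$.

Statements 1 and 3 extend to degenerate laws by restriction to the affine hull. Linear images of log-concave vectors are log-concave.

Under Assumption (b), Lemma B.26 of Bai and Silverstein (2010) gives
$$\|x'Ax-\operatorname{tr}A\|_q\le C_q\|A\|_{HS}.\tag{A.2}$$

Bounding moment tensors by the Poincaré constant, as in part (iii) below, is a familiar device in convex geometry; see Jiang, Lee and Vempala (2020).

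**Lemma A.1.** *Suppose that Assumption (a) or (b) holds. Let $H$ be a subspace of dimension $k$, and put $y=P_Hx$. Then:*

*(i) $\|y'Ay-\operatorname{tr}A\|_q\le\lambda\|A\|_{HS}$ for every $q\ge1$ and every matrix $A$ supported on $H$;*

*(ii) $|\nu(H)|\le Ck$;*

*(iii) $\|\kappa_H\|_{HS}^2\le\lambda k$.*

*Proof.* Under (b), parts (i) and (ii) follow from (A.2). Also $\kappa_H=\sum_i\kappa_{iiii}(P_He_i)^{\otimes4}$, so
$$\|\kappa_H\|_{HS}^2\le C\sum_{i,j}(P_H)_{ij}^4\le Ck .$$

Under (a), identify $H$ with $\mathbb R^k$, choosing the first axis to contain $\mathbb Ey$. Then $y$ is log-concave and $\mathbb Eyy'=I$. Its coordinates $y^2,\dots,y^k$ form a centered vector with identity covariance.

Since $\mathbb E|(A+A')y|^2\le4\|A\|_{HS}^2$, part (i) follows from statements 1 and 3. Part (ii) follows by applying statement 2 to the last $k-1$ coordinates and statement 3 to the first.

For (iii), let $\Theta$ be a symmetric 3-tensor on $H$. Put
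$$t_a=\sum_c\Theta_{acc},\qquad f(v)=\Theta(v,v,v)-3t'v .$$
Each derivative $\partial_af(y)=3\big(\sum_{b,c}\Theta_{abc}y^by^c-t_a\big)$ is a centered quadratic form. Hence (i) and (A.1) give $\operatorname{Var}f(y)\le\lambda\|\Theta\|_{HS}^2$. For $i\ge2$, the coordinate $y^i$ is centered with unit variance, so
$$\Big|\sum_{a,b,c}\kappa_{iabc}\Theta_{abc}\Big|=|\mathbb E\,y^if(y)|\le\lambda\|\Theta\|_{HS}.$$
Taking $\Theta_{abc}=\kappa_{iabc}$ yields $\sum_{a,b,c}\kappa_{iabc}^2\le\lambda$. Every entry of $\kappa_H$ other than $\kappa_{1111}$ has an index $i\ge2$, and $\kappa_{1111}$ is bounded by statement 3. Summing over $i$ and using symmetry proves (iii). ∎

## References

Alonso-Gutiérrez, D., Besau, F., Grote, J., Kabluchko, Z., Reitzner, M., Thäle, C., Vritsiou, B.-H. and Werner, E. (2021). Asymptotic normality for random simplices and convex bodies in high dimensions. *Proc. Amer. Math. Soc.* **149**.

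Bai, Z. and Silverstein, J. W. (2010). *Spectral Analysis of Large Dimensional Random Matrices*, 2nd ed. Springer.

Bao, Z., Pan, G. and Zhou, W. (2015). The logarithmic law of random determinant. *Bernoulli* **21**.

Bao, Z. and Xu, X. (2022). Extreme eigenvalues of log-concave ensemble. arXiv:2212.11634.

Beck, D., Lv, Z. and Potechin, A. (2023). The sixth moment of random determinants. *J. Integer Seq.* **26**.

Bourgain, J. (1991). On the distribution of polynomials on high dimensional convex sets. *Lecture Notes in Math.* **1469**.

Buchta, C. and Reitzner, M. (2001). The convex hull of random points in a tetrahedron. *J. Reine Angew. Math.* **536**.

Carbery, A. and Wright, J. (2001). Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. *Math. Res. Lett.* **8**.

Chen, G. and Lyu, X. (2026). Tracy–Widom law for sample covariance matrices under quadratic form concentration. arXiv:2610.41416.

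Courtade, T., Fathi, M. and Pananjady, A. (2019). Existence of Stein kernels under a spectral gap, and discrepancy bounds. *Ann. Inst. Henri Poincaré Probab. Stat.* **55**.

Fan, Z., Ma, R., Paquette, E. and Wang, Z. (2026). Anisotropic local law for non-separable sample covariance matrices. arXiv:2602.17960.

Girko, V. L. (1979). The central limit theorem for random determinants. *Theory Probab. Appl.* **24**.

Grote, J., Kabluchko, Z. and Thäle, C. (2019). Limit theorems for random simplices in high dimensions. *ALEA* **16**.

Gusakova, A., Heiny, J. and Thäle, C. (2023). The volume of random simplices from elliptical distributions in high dimension. *Stochastic Process. Appl.* **164**.

Heiny, J., Johnston, S. and Prochno, J. (2022). Thin-shell theory for rotationally invariant random simplices. *Electron. J. Probab.* **27**.

Hu, J., Li, W., Liu, Z. and Zhou, W. (2019). High-dimensional covariance matrices in elliptical distributions with application to spherical test. *Ann. Statist.* **47**, 527–555.

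Jiang, H., Lee, Y. T. and Vempala, S. (2020). A generalized central limit conjecture for convex bodies. In *Geometric Aspects of Functional Analysis*. Springer.

Kingman, J. F. C. (1969). Random secants of a convex body. *J. Appl. Probab.* **6**.

Klartag, B. (2023). Logarithmic bounds for isoperimetry and slices of convex sets. *Ars Inven. Anal.*

Klartag, B. and Lehec, J. (2025). Thin-shell bounds via parallel coupling. arXiv:2507.15495.

Klee, V. (1969). What is the expected volume of a simplex whose vertices are chosen at random from a given convex body? *Amer. Math. Monthly* **76**.

Liu, S.-H., Shao, Q.-M., Shi, H. and Xu, J.-Y. (2026). Universality transitions in the logarithmic law of random determinants beyond the fourth moment. arXiv:2609.11688.

Ma, R. and Misiakiewicz, T. (2026). The anisotropic local law for sample covariance matrices under quadratic-form concentration. arXiv:2609.09440.

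Meckes, M. (2005). Sylvester's problem for symmetric convex bodies and related problems. *Monatsh. Math.* **145**.

Nguyen, H. and Vu, V. (2014). Random matrices: law of the determinant. *Ann. Probab.* **42**.

Nyquist, H., Rice, S. O. and Riordan, J. (1954). The distribution of random determinants. *Quart. Appl. Math.* **12**.

Pivovarov, P. (2010). On determinants and the volume of random polytopes in isotropic convex bodies. *Geom. Dedicata* **149**.

Zinani, A. (2003). The expected volume of a tetrahedron whose vertices are chosen at random in the interior of a cube. *Monatsh. Math.* **139**.
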